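\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Uniqueness of tangent maps and the regularity of the target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tangent maps of energy minimising maps are known to be unique if one of them is smooth away from the origin and the target is real analytic. For smooth targets this can fail. We determine how much regularity is needed: uniqueness holds throughout a Denjoy--Carleman class of targets if and only if the class is quasianalytic, and the same is true for limits of harmonic map flow. In every other class we construct a four-dimensional target for which, in each domain dimension $n\geq3$, every minimiser with boundary values in a fixed open set has a continuum of tangent maps at every singular point.
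\end{abstract}

\maketitle

\section{Introduction and results}

In 1982 Schoen and Uhlenbeck \cite{SU1} proved that an energy minimising map from a domain in $\R^n$ to a closed manifold is smooth outside a set of dimension at most $n-3$. Near a singular point, such a map is modelled on a homogeneous \emph{tangent map}, obtained by rescaling along a sequence of radii $r_i\to0$. How well this model describes the singularity depends on whether other sequences of radii lead to the same limit. Simon \cite{Simon83} showed that they do if the target is real analytic and one tangent map is smooth away from the origin. The second condition always holds when $n=3$. His method, an infinite-dimensional version of the gradient inequality of \L{}ojasiewicz, also gives the uniqueness of smooth limits of harmonic map flow.

Some hypothesis on the target is necessary. Although smoothness is enough for maps from three dimensions to surfaces, by work of Gulliver and White \cite{GW}, White \cite{White} constructed a harmonic map from $B^3$ to a smooth warped product with a circle of tangent maps at the origin. That map is not shown to be minimising. In the same note he announced a minimising example from $B^4$ to a five-manifold, for which nonuniqueness occurs at some singular point for an open set of boundary data; the proof is not included there. Hirsch \cite{Hirsch} has given a complete construction of minimising examples, also for the $p$-energy, in sufficiently large dimensions and for particular boundary data. Nonconvergent harmonic map flows into smooth targets were found by Topping \cite{Topping}.

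This leaves the problem of locating the point between $C^\infty$ and real analytic at which uniqueness is lost. Would Gevrey regularity suffice, for example, and is there any class beyond the analytic one in which Simon's theorem survives? One can also ask how badly uniqueness can fail. Naber and Valtorta \cite{NV} have shown that the singular set is rectifiable for all smooth targets, and one might hope that a small change of the boundary data would restore uniqueness at most singular points. We answer these questions on the standard scale of Denjoy--Carleman classes, which we now recall.

A \emph{weight sequence} is a nondecreasing sequence $M=(M_k)_{k\geq0}$ with $M_0=1$ and $M_k^2\leq M_{k-1}M_{k+1}$. A smooth function $f$ is of class $C^M$ if on each compact set there is a constant $C$ with
\[
|\partial^\beta f|\leq C^{|\beta|+1}\,|\beta|!\,M_{|\beta|}\qquad\text{for every multi-index }\beta .
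\]
This class contains the analytic functions and is closed under products and composition \cite{BM}. By the Denjoy--Carleman theorem it contains no nontrivial compactly supported function precisely when
\begin{equation}\label{eq:qa}
\sum_{k=1}^\infty\frac{M_{k-1}}{kM_k}=\infty ,
\end{equation}
in which case $M$ is called \emph{quasianalytic}. The choice $M_k=1$ gives the analytic functions. The Gevrey sequences $M_k=(k!)^\sigma$, $\sigma>0$, are not quasianalytic. The sequences $M_k=\prod_{i=1}^k(\log(i+3))^\sigma$, $\sigma>0$, define classes strictly between these, and are quasianalytic exactly when $\sigma\leq1$. By a \emph{$C^M$ target} we mean a closed real analytic manifold $N$ with a Riemannian metric $g_N$ whose coefficients in analytic charts are of class $C^M$.

Throughout, $\Omega\subset\R^n$ is a bounded connected open set with smooth boundary, and $n\geq3$. A map $u\in W^{1,2}(\Omega,N)$ is \emph{minimising} if it minimises
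\[
E(u)=\frac12\int_\Omega|\na u|_{g_N}^2
\]
among maps with the same trace. A tangent map at $z\in\Omega$ is a limit in $W^{1,2}_{loc}(\R^n)$ of maps $u(z+r_i\,\cdot\,)$ with $r_i\downarrow0$. We call it \emph{regular} if it is smooth away from the origin.

For our first main result, let $\T=(\R/8\Z)^{d+1}$ be a flat torus with coordinates $(x,s)=(x_1,\dots,x_d,s)$, and consider its open subset
\[
U=(-\tfrac12,\tfrac12)^d\times(0,1).
\]

\begin{thm}\label{thm:main}
Let $M$ be a weight sequence that is not quasianalytic, let $K\subset(-\frac12,\frac12)^d$ be a nonempty compact connected set, and let $\eps>0$. Then there is a smooth function $F\colon\T\to[0,\infty)$, with $|\partial^\beta F|\leq\eps|\beta|!\,M_{|\beta|}$ for all $\beta$, which has the following property.

Let $(Y,g_Y)$ be any closed Riemannian manifold and set
\begin{equation}\label{eq:target}
N=\T\times Y,\qquad g_N=g_\T+(1+F)\,g_Y .
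\end{equation}
Let $u\colon\Omega\to N$ be any minimising map, in any dimension $n\geq3$, whose boundary values lie in $U\times Y$. Then at every singular point of $u$ in $\Omega$:
\begin{itemize}
\item the $\T$-component of each tangent map is a constant $(p,0)$ with $p\in K$;
\item each $p\in K$ arises from some tangent map.
\end{itemize}
\end{thm}

If $Y$ is analytic then \eqref{eq:target} is a $C^M$ target. No symmetry is assumed of $u$, and its singularities need not be isolated. Since singularities can be forced topologically, we obtain the following, which to our knowledge is new even among $C^\infty$ targets.

\begin{cor}\label{cor:open}
If $M$ is not quasianalytic, there is a $C^M$ metric on $T^2\times S^2$ with the following property. For each $n\geq3$ there are a domain $\Omega\subset\R^n$, equal to $B^3$ if $n=3$, and a nonempty $C^0$-open set of smooth boundary data, for which minimisers exist and every minimiser $u$ satisfies $\mathcal H^{n-3}(\operatorname{sing}u)>0$ and has uncountably many tangent maps, with pairwise disjoint images, at each of its singular points.
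\end{cor}

We can also prescribe the set of all tangent maps. Its only restrictions, when the tangent maps are regular, turn out to be connectedness, compactness and finite dimension; see Remark \ref{rem:converse}.

\begin{cor}\label{cor:continuum}
If $M$ is not quasianalytic, then every nonempty compact connected metric space of finite topological dimension is homeomorphic to the set of tangent maps at $0$ of a minimising map from $B^7$ to a $C^M$ target. All of these tangent maps are regular.
\end{cor}

Harmonic map flow into a closed target of nonpositive curvature has a unique limit, by Hartman \cite{Hartman}. The next corollary shows that this conclusion is unstable in each of the classes above.

\begin{cor}\label{cor:flow}
If $M$ is not quasianalytic, there are $C^M$ metrics on $T^3$, arbitrarily close in $C^\infty$ to a flat metric, for which some harmonic map flow from $S^1$ is bounded in every $C^k$ but does not converge as $t\to\infty$.
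\end{cor}

Our second main result rules out this behaviour, for regular tangent maps and smooth limits, as soon as \eqref{eq:qa} holds.

\begin{thm}\label{thm:qa}
Let $M$ be a quasianalytic weight sequence and let $(N,g_N)$ be a $C^M$ target.
\begin{enumerate}
\item If a minimising map $u\colon\Omega\to N$ has a regular tangent map at $z\in\Omega$, then it has no other tangent map at $z$.
\item If $u\colon[0,\infty)\times\Sigma\to N$ is a smooth harmonic map flow from a smooth closed Riemannian manifold $\Sigma$, and $u(t_i)\to\varphi$ smoothly for some $t_i\to\infty$, then $u(t)\to\varphi$ smoothly as $t\to\infty$.
\end{enumerate}
\end{thm}

As in Simon's theorem, nothing is asserted at points where no tangent map is regular. Such points do not exist when $n=3$ \cite{SU1}. Combining Theorem \ref{thm:qa} with Corollaries \ref{cor:open} and \ref{cor:flow} therefore gives the exact threshold.

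\begin{cor}
For a weight sequence $M$ the following are equivalent.
\begin{enumerate}
\item $M$ is quasianalytic.
\item Minimising maps from $B^3$ to $C^M$ targets have a unique tangent map at every point.
\item In all dimensions, regular tangent maps of minimising maps to $C^M$ targets are unique.
\item Every smooth harmonic map flow from a closed manifold to a $C^M$ target that converges smoothly along some sequence $t_i\to\infty$ converges as $t\to\infty$.
\end{enumerate}
\end{cor}

Section \ref{sec:2} contains the proof of Theorem \ref{thm:main} and of Corollaries \ref{cor:open}--\ref{cor:flow}. Theorem \ref{thm:qa} is proved in Section \ref{sec:3}. There we follow Simon's scheme; the additional point is that his finite-dimensional reduction stays within a quasianalytic class, where a gradient inequality of Bierstone and Milman \cite{BM} is available.

\section{Proof of Theorem \ref{thm:main}}\label{sec:2}

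The use of a warped product whose warping function is flat along a hypersurface is due to White \cite{White}, and appears also in \cite{Topping}. In White's example symmetry reduces the problem to an ODE, whose solution is trapped in a spiral valley. A general minimiser satisfies no ODE, so we use a different warping function, designed to be compatible with the maximum principle.

The coordinate $s$ will be subharmonic and will decay slowly to zero at a singular point, thus acting as a clock. While $s$ is of order $2^{-j}$, the coordinate $x$ is attracted to a point $p_j\in K$, and the clock is made to stall for long enough that $x$ gets close to $p_j$. About the $Y$-component of the map we will need only upper and lower bounds on integrals of its energy density.

Write $A_k=k!\,M_k$. This sequence is log-convex with $A_0=1$, so $A_kA_l\leq A_{k+l}$. We start with a classical fact.

\begin{lemma}\label{lem:bump}
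Suppose that $M$ is not quasianalytic. If a compact interval $I$ is contained in an open interval $I'$, then there is $\chi\in C_c^\infty(I',[0,1])$ with $\chi=1$ on $I$ and $\sup_k\norm{\chi^{(k)}}_{L^\infty}/A_k<\infty$.
\end{lemma}

\begin{proof}
For $\tau>0$ put $\lambda_0=\tau$ and $\lambda_k=\min(\tau,2A_{k-1}/A_k)$. This sequence is nonincreasing, and since \eqref{eq:qa} fails, $\lambda=\sum\lambda_k$ tends to zero with $\tau$. By \cite[Theorem 1.3.5]{Hormander} there is a smooth function $\rho\geq0$ of integral one, supported in $[0,\lambda]$, with $|\rho^{(k)}|\leq2^k/(\lambda_0\cdots\lambda_k)\leq C(\tau)A_k$. For small $\tau$, convolve $\rho$ with the indicator function of an interval slightly larger than $I$.
\end{proof}

All cut-off functions in the following construction are taken from this lemma. Choose an even cut-off $\chi$, equal to $1$ on $[-1,1]$ and supported in $(-\frac54,\frac54)$, and set
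\[
V(x)=\sum_{i=1}^d\int_0^{x_i}\tau\chi(\tau)\,d\tau .
\]
Then $V$ is nonnegative, bounded and nondecreasing in each $|x_i|$, and $V(x)=\frac12|x|^2$ on $[-1,1]^d$.

Next choose points $p_j\in K$, $j\geq1$, such that
\begin{equation}\label{eq:pj}
|p_{j+1}-p_j|\to0\quad\text{and every point of $K$ is a subsequential limit of $(p_j)$.}
\end{equation}
To do so, for $k=1,2,\dots$ in turn, visit a finite $\frac1k$-dense subset of $K$ using steps in $K$ of length at most $\frac1k$. This is possible because $K$ is connected.

Let $\ell_j=2^{-j-3}$, so that the intervals $[8\ell_j,16\ell_j]$ cover $(0,1]$. We choose functions $b_j,c_j,\omega_j\colon\R\to[0,1]$ such that
\begin{itemize}
\item $b_j=1$ on $[10\ell_j,14\ell_j]$, and $b_j$ is supported in $(9\ell_j,15\ell_j)$;
\item $c_j=1$ on $[9\ell_j,10\ell_j]\cup[14\ell_j,15\ell_j]$, and $c_j$ is supported in $(8\ell_j,11\ell_j)\cup(13\ell_j,16\ell_j)$;
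\item $\omega_j=1$ on $[\frac{15}2\ell_j,\frac{33}2\ell_j]$, and $\omega_j$ is supported in $(7\ell_j,17\ell_j)$.
\end{itemize}
On the cube $[-2,2]^{d+1}$ define
\[
G_j(x,s)=b_j(s)V(x-p_j)+\norm{V}_{L^\infty}\norm{b_j'}_{L^\infty}\int_0^sc_j,
\qquad H_j(s)=\int_0^s\omega_j .
\]
Since $c_j=1$ on the support of $b_j'$, we have $\partial_sG_j\geq0$. There are constants $L_j\geq1$ with $|\partial^\beta G_j|+|\partial^\beta H_j|\leq L_jA_{|\beta|}$ for all $\beta$. We choose numbers $a_j>0$ recursively so that
\begin{equation}\label{eq:aj}
a_jL_j\leq\eps2^{-j},\qquad a_j\leq(\ell_j/L_j)^{11},\qquad a_{j+1}L_{j+1}\leq\tfrac12a_j^3 .
\end{equation}
In particular $\sum_{i>j}a_iL_i\leq a_j^3$. Finally we set
\begin{equation}\label{eq:F}
F=\sum_{j=1}^\infty\big(a_jG_j+a_j^2H_j\big).
\end{equation}
Then $F\geq0$, $\partial_sF\geq0$ and $|\partial^\beta F|\leq\eps A_{|\beta|}$ on the cube. Near each face of the cube, $F$ is independent of the coordinate normal to that face. It therefore extends by even reflection to a smooth function on $\T$ with the same bounds. Explicitly, we compose each coordinate with the folding map $\kappa\colon\R/8\Z\to[-2,2]$, given by $\kappa(t)=t$ on $[-2,2]$ and $\kappa(t)=4-t$ on $[2,6]$.

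The gradient of the $j$th term of \eqref{eq:F} vanishes on the cube unless $7\ell_j<s<17\ell_j$. Using \eqref{eq:aj} we read off the following properties on $\overline U$, with $C$ independent of $j$:
\begin{align}
|\na F|&\leq Cs^2,\label{eq:F1}\\
\partial_sF&\geq a_j^2&&\text{if }\tfrac{15}2\ell_j\leq s\leq\tfrac{33}2\ell_j,\label{eq:F2}\\
\partial_sF&\leq Ca_jL_j&&\text{if }s\leq14\ell_j,\label{eq:F3}\\
\partial_sF&=a_j^2&&\text{if }11\ell_j\leq s\leq13\ell_j,\label{eq:F4}\\
\na_xF&=\sum_ia_ib_i(s)(x-p_i).\label{eq:F5}
\end{align}
Note that \eqref{eq:F2} gives $\partial_sF>0$ for $0<s\leq1$.

From now on $u=(v,w)\colon\Omega\to\T\times Y$ is a minimiser as in the theorem.

\begin{lemma}\label{lem:confine}
We have $v\in\overline U$ almost everywhere.
\end{lemma}

\begin{proof}
Write $\overline U=\prod_iI_i$. Define $R\colon\T\to\overline U$ by applying $\kappa$ to each coordinate and then projecting to the nearest point of $I_i$. This map is $1$-Lipschitz in each coordinate and fixes $\overline U$. Moreover $F\circ R\leq F$, because $F=0$ for $s\in[-2,0]$, $\partial_sF\geq0$ on the cube, and the projection does not increase any coordinate of $x-p_j$ in absolute value.

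Comparing $u$ with $(R\circ v,w)$, we find that $|\na(R\circ v)_i|=|\na v_i|$ almost everywhere, for each $i$. Hence $\na v_i=0$ almost everywhere on the set where $v_i$ lies neither in $I_i$ nor in its mirror image $4-I_i$. Let $\vartheta$ be a Lipschitz function on $\R/8\Z$ that vanishes exactly on $I_i$ and is constant on $4-I_i$. Then $\vartheta\circ v_i$ has zero gradient and zero trace, so it vanishes.
\end{proof}

We can thus view $v=(x,s)$ as a map into $\overline U\subset\R^{d+1}$. Varying $v$ with $w$ fixed gives
\begin{equation}\label{eq:EL}
\Delta v=e\,\na F(v),\qquad\text{where }e:=\tfrac12|\na w|_{g_Y}^2 ,
\end{equation}
weakly, with test functions in $W^{1,2}_0\cap L^\infty$. In particular $s$ is nonnegative and subharmonic.

Fix a singular point of $u$, which we take to be the origin. In the rest of the proof all radii are small, and positive constants $c,C$ may depend on $u$ and on this point, but not on $r$ or $j$. We use two facts about minimising maps into closed manifolds.
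\begin{itemize}
\item The quantity $r^{2-n}\int_{B_r}|\na u|^2$ is nondecreasing in $r$. Every sequence $u(r_i\,\cdot\,)$ with $r_i\downarrow0$ has a subsequence converging strongly in $W^{1,2}_{loc}$, and the limit is homogeneous of degree zero. It is nonconstant because $0$ is singular. See \cite{SU1,Luckhaus}, or \cite[Chapters 2 and 3]{SimonBook}.
\item If a minimising map on $B_2$ has energy at most $\Lambda$, then for each $q<3$ the $L^q(B_1)$ norm of its gradient is bounded in terms of $n,N,\Lambda$ and $q$. This is due to Cheeger and Naber \cite{CN}.
\end{itemize}

\begin{lemma}\label{lem:e}
For all small $r$ and all measurable $Z\subset B_r$,
\begin{equation}\label{eq:e}
r^{2-n}\int_Ze\leq C\Big(\frac{|Z|}{|B_r|}\Big)^{1/5}\qquad\text{and}\qquad r^{2-n}\int_{B_r}e\geq c .
\end{equation}
In particular $r^{2-n}\int_{B_r\setminus Z}e\geq c/2$ whenever $|Z|/|B_r|$ is sufficiently small.
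\end{lemma}

\begin{proof}
For the first estimate, apply the second fact to $u(r\,\cdot\,)$ with $q=\frac52$ and use H\"older's inequality. If the second estimate failed, there would be a tangent map with constant $Y$-component. By \eqref{eq:EL} its $\T$-component would be harmonic on $B_1$, and hence constant by homogeneity. This is a contradiction.
\end{proof}

We write $\bar f(r)$ for the mean of a function $f$ over $\partial B_r$. If $f\in W^{1,2}$ and $\Delta f\in L^1$, then $\bar f$ is $C^1$ for $r>0$, and
\begin{equation}\label{eq:mean}
r\bar f'(r)=\frac{r^{2-n}}{|S^{n-1}|}\int_{B_r}\Delta f .
\end{equation}
Put
\[
S(r)=\esssup_{B_r}s,\qquad m(r)=r^{2-n}\int_{B_r}\Delta s=r^{2-n}\int_{B_r}e\,\partial_sF(v),
\]
and let $h_r$ be the harmonic function on $B_r$ with the same trace as $s$. Then $0\leq s\leq h_r\leq S(r)$. Testing the equation for $h_r-s$ with the function $y\mapsto r^2-|y|^2$ gives
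\begin{equation}\label{eq:replace}
\fint_{B_r}(h_r-s)\leq Cm(r).
\end{equation}
Our next lemma says that $s$ tends to zero, but is almost constant on each small ball relative to its own size.

\begin{lemma}\label{lem:clock}
We have $s>0$ almost everywhere. As $r\downarrow0$,
\begin{equation}\label{eq:clock}
S(r)\to0\qquad\text{and}\qquad\frac1{S(2r)}\fint_{B_r}s\to1 .
\end{equation}
\end{lemma}

\begin{proof}
Since $s$ is subharmonic, $S(r)$ and $\fint_{B_r}s$ have the same limit $s_*$, the value at $0$ of the upper semicontinuous representative. Suppose that $s_*>0$. Then $s\geq s_*/2$ on $B_r$ outside a set of relative measure $o(1)$, so \eqref{eq:F2} and Lemma \ref{lem:e} give $m(r)\geq c$. By \eqref{eq:mean} this forces $\bar s(r)\to-\infty$, which is absurd. Thus $S(r)\to0$.

Following Moser, we test the equation for $s$ with $\zeta^2/(s+\delta)$, where $\zeta\in C_c^\infty(\Omega)$ and $\delta>0$. By \eqref{eq:F1} this yields
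\[
\int\zeta^2|\na\log(s+\delta)|^2\leq4\int|\na\zeta|^2+C\int e\,\zeta^2 .
\]
The trace of $s$ is positive, so $s\not\equiv0$. As $\Omega$ is connected, the Poincar\'e inequality lets us pass to the limit $\delta\downarrow0$ and conclude that $\log s\in W^{1,2}_{loc}(\Omega)$. In particular $s>0$ almost everywhere. By \eqref{eq:e} we also have $\int_{B_r}|\na\log s|^2\leq Cr^{n-2}$, so the means of $\log s$ over $B_r$ and $B_{r/2}$ differ by at most $C$. Hence $S(r)\geq r^C$ for small $r$. Consequently there is a number $D\geq2\cdot3^n$ such that
\begin{equation}\label{eq:doubling}
S(2r)\leq DS(r)
\end{equation}
along some sequence of radii tending to zero.

To propagate this estimate, note that $m(r)\leq CS(r)^2$ by \eqref{eq:F1} and \eqref{eq:e}. For $0<\tau<1$, Harnack's inequality gives $h_r\geq(\frac{1-\tau}{1+\tau})^nS(\tau r)$ on $B_{\tau r}$. Together with \eqref{eq:replace} this shows that
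\begin{equation}\label{eq:harnack}
\fint_{B_\rho}s\geq\Big(\frac{1-\tau}{1+\tau}\Big)^nS(\tau r)-C\Big(\frac r\rho\Big)^nS(r)^2\qquad\text{for }0<\rho\leq\tau r .
\end{equation}
If \eqref{eq:doubling} holds at a sufficiently small radius $r$, then \eqref{eq:harnack} on $B_{2r}$, with $\tau=\frac12$, gives
\[
S(r/2)\geq\big(3^{-n}-CDS(2r)\big)S(r)\geq S(r)/D .
\]
So \eqref{eq:doubling} holds at $r/2$. By induction and monotonicity, $S(2r)\leq D^2S(r)$ for all small $r$.

Finally fix $\tau$ and apply \eqref{eq:harnack} on $B_{2r/\tau}$ with $\rho=r$. By the doubling estimate the last term is $o(S(2r))$. Hence the quotient in \eqref{eq:clock}, which is at most $1$, has lower limit at least $(\frac{1-\tau}{1+\tau})^n$. Now let $\tau\downarrow0$.
\end{proof}

Since $\fint_{B_r}s\leq\bar s(r)\leq S(r)\leq S(2r)$, the lemma implies that
\begin{equation}\label{eq:sconst}
S(2r)=(1+o(1))\bar s(r)\qquad\text{and}\qquad\fint_{B_r}|s-\bar s(r)|=o(\bar s(r)).
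\end{equation}
It also implies, by \eqref{eq:EL}, \eqref{eq:F1} and \eqref{eq:e}, that the $\T$-component of every tangent map is harmonic, and so constant. As the convergence to tangent maps is strong, $r^{2-n}\int_{B_r}|\na v|^2\to0$. The Poincar\'e and trace inequalities then give
\begin{equation}\label{eq:xconst}
\fint_{B_r}|x-\bar x(r)|^2+\fint_{\partial B_r}|x-\bar x(r)|^2\to0 .
\end{equation}

By \eqref{eq:mean}, the function $\bar s$ is strictly increasing, and it tends to $0$ as $r\downarrow0$. For large $j$ we can therefore define radii $\rho_{j+1}<r_j^-<r_j^+<\rho_j$ by
\[
\bar s(\rho_j)=16\ell_j,\qquad\bar s(r_j^+)=\tfrac{25}2\ell_j,\qquad\bar s(r_j^-)=12\ell_j .
\]
On the logarithmic scale of radii, the attraction to $p_j$ acts at a rate of order $a_j$, and the attraction to all later points at a rate at most of order $a_j^3$. The following lemma shows that there is enough time for the first to take effect, but not for the second.

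\begin{lemma}\label{lem:time}
For large $j$ we have $\log(\rho_j/\rho_{j+1})\leq Ca_j^{-2}$, and $a_j\log(r_j^+/r_j^-)\to\infty$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Let $r\in[\rho_{j+1},\rho_j]$, so that $\bar s(r)\in[8\ell_j,16\ell_j]$. By \eqref{eq:sconst}, the condition in \eqref{eq:F2} holds on $B_r$ outside a set of relative measure $o(1)$. Lemma \ref{lem:e} gives $m(r)\geq ca_j^2$, and the first claim follows by integrating \eqref{eq:mean}.

Now let $r\in[r_j^-,r_j^+]$. For large $j$ we have $S(2r)\leq13\ell_j$ by \eqref{eq:sconst}. So \eqref{eq:F3} applies throughout $B_{2r}$, and $m(2r)\leq Ca_jL_j$. The much better bound \eqref{eq:F4} applies on $B_r$ outside the set
\[
Z=B_r\cap\{s<11\ell_j\},
\]
whose measure we now estimate. The function $S(2r)-h_{2r}$ is nonnegative and harmonic on $B_{2r}$, and its value at the origin is $S(2r)-\bar s(2r)=o(\ell_j)$. As $S(2r)\geq12\ell_j$, Harnack's inequality gives $h_{2r}\geq\frac{23}2\ell_j$ on $B_r$ for large $j$. Thus $h_{2r}-s\geq\frac12\ell_j$ on $Z$, and \eqref{eq:replace} yields
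\[
\frac{|Z|}{|B_r|}\leq\frac{Ca_jL_j}{\ell_j}.
\]
Using \eqref{eq:e} and then \eqref{eq:aj}, we obtain
\[
m(r)\leq Ca_j^2+Ca_jL_j\Big(\frac{a_jL_j}{\ell_j}\Big)^{1/5}\leq Ca_j\ell_j^2 .
\]
Integrating \eqref{eq:mean} from $r_j^-$ to $r_j^+$ gives $\frac12\ell_j\leq Ca_j\ell_j^2\log(r_j^+/r_j^-)$, which proves the second claim.
\end{proof}

We can now follow the motion of $x$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f_j=|x-p_j|^2$, so that $0\leq f_j\leq d$. For large $j$ we have $S(\rho_j)<18\ell_j=9\ell_{j-1}$, and hence $b_i(s)=0$ on $B_{\rho_j}$ for all $i<j$. By \eqref{eq:EL} and \eqref{eq:F5},
\[
\Delta f_j=2|\na x|^2+2e\,(x-p_j)\cdot\na_xF(v)\geq2a_j\,e\,b_j(s)f_j-Ca_j^3\,e\qquad\text{on }B_{\rho_j}.
\]
Set $W_j(r)=r^{2-n}\int_{B_r}e\,b_j(s)f_j\geq0$. We integrate \eqref{eq:mean}, using \eqref{eq:e} and the first part of Lemma \ref{lem:time}, to find that
\begin{equation}\label{eq:fj}
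\bar f_j(r)+ca_j\int_r^\rho W_j(\tau)\,\frac{d\tau}\tau\leq\bar f_j(\rho)+Ca_j
\qquad\text{for }\rho_{j+1}\leq r\leq\rho\leq\rho_j .
\end{equation}
By \eqref{eq:xconst} we also have, uniformly for $r\in[\rho_{j+1},\rho_j]$ as $j\to\infty$,
\begin{equation}\label{eq:fbar}
\bar f_j(r)=|\bar x(r)-p_j|^2+o(1).
\end{equation}

The right-hand side of \eqref{eq:fj} is bounded. So the second part of Lemma \ref{lem:time} provides radii $\tau_j\in[r_j^-,r_j^+]$ with $W_j(\tau_j)\to0$. By \eqref{eq:sconst} and \eqref{eq:xconst}, outside a subset of $B_{\tau_j}$ of relative measure $o(1)$ we have both $b_j(s)=1$ and $|x-\bar x(\tau_j)|=o(1)$. Lemma \ref{lem:e} therefore gives $W_j(\tau_j)\geq c|\bar x(\tau_j)-p_j|^2-o(1)$, and so
\[
|\bar x(\tau_j)-p_j|\to0 .
\]

Now \eqref{eq:fj} and \eqref{eq:fbar}, with $\rho=\tau_j$ and $r=\rho_{j+1}$, show that $|\bar x(\rho_{j+1})-p_j|\to0$. By \eqref{eq:pj} it follows that $|\bar x(\rho_j)-p_j|\to0$. Applying \eqref{eq:fj} and \eqref{eq:fbar} once more, with $\rho=\rho_j$, we conclude that
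\[
\sup_{\rho_{j+1}\leq r\leq\rho_j}|\bar x(r)-p_j|\to0\qquad\text{as }j\to\infty .
\]
Hence the set of subsequential limits of $\bar x(r)$ as $r\downarrow0$ is exactly $K$. By \eqref{eq:clock} and \eqref{eq:xconst}, the $\T$-component of a tangent map obtained along radii $r_i$ is the constant $(\lim\bar x(r_i),0)$. Since every sequence $r_i\downarrow0$ has a subsequence that yields a tangent map, both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Take $d=1$, $K=[-\frac14,\frac14]$ and $Y=S^2$. For $n\geq4$ let $\Omega$ be a thin tubular neighbourhood of a round $S^{n-3}\subset\R^n$. It is fibred by normal three-balls; for $n=3$ we regard $\Omega=B^3$ as a single fibre. Consider the smooth maps $\partial\Omega\to U\times S^2$ whose second component has nonzero degree on the boundary of each fibre. They form a nonempty $C^0$-open set. Extending homogeneously in each fibre gives a map of finite energy, so minimisers exist.

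Every minimiser is smooth near $\partial\Omega$ by \cite{SU2}, so the degree condition forces a singular point in each fibre. For $n\geq4$ the singular set therefore has a Lipschitz projection onto $S^{n-3}$. In all cases it has positive $\mathcal H^{n-3}$ measure. Theorem \ref{thm:main} applies at each of its points, and tangent maps belonging to different $p\in K$ have disjoint images.
\end{proof}

For the next proof we need a minimiser whose $Y$-component is known exactly. We obtain it from Hardy's inequality, by an argument that goes back to J\"ager and Kaul \cite{JK}; compare also the high-dimensional examples in \cite{Hirsch}.

\begin{proof}[Proof of Corollary \ref{cor:continuum}]
By the Menger--N\"obeling embedding theorem, the given space is homeomorphic to a set $K\subset(-\frac12,\frac12)^d$ for some $d$. Let $F$ be as in Theorem \ref{thm:main}, with $\eps$ small, and let $Y=S^6$. On $B^7$ put $w_0(y)=y/|y|$, so that $|\na w_0|^2=6/|y|^2$, and recall Hardy's inequality
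\[
\int|\zeta|^2|y|^{-2}\leq\tfrac4{25}\int|\na\zeta|^2\qquad\text{for }\zeta\in W^{1,2}_0(B^7).
\]
Fix $q\in U$, regard $F$ as a periodic function on $\R^{d+1}$, and let $v_0$ minimise
\[
J(v)=\int_{B^7}|\na v|^2+6(1+F(v))|y|^{-2}
\]
over $q+W^{1,2}_0(B^7,\R^{d+1})$. For small $\eps$, Hardy's inequality gives $J(v_0+\zeta)\geq J(v_0)+\frac12\int|\na\zeta|^2$. Thus $v_0$ is unique, and therefore radial.

Let $(v,w)$ be a map into $N$ with the same trace as $(v_0,w_0)$. By \cite{BZ}, $v$ lifts to a map in $q+W^{1,2}_0(B^7,\R^{d+1})$. Set $\zeta=v-v_0$ and $\eta=w-w_0$. As $v_0$ is radial, integration by parts on each sphere $\partial B_r$, together with $2w_0\cdot\eta=-|\eta|^2$, gives
\[
\int(1+F(v_0))\big(|\na w|^2-|\na w_0|^2\big)=\int(1+F(v_0))\Big(|\na\eta|^2-\frac{6|\eta|^2}{|y|^2}\Big)\geq\big(\tfrac1{25}-\eps\big)\int|\na\eta|^2 .
\]
Since $|F(v)-F(v_0)|\leq C\eps\min(1,|\zeta|)$, replacing $F(v_0)$ by $F(v)$ on the left changes the integral by at most $C\eps\int(|\na\eta|^2+|\zeta||\na\eta|/|y|)$. Adding $J(v)-J(v_0)$ and using Hardy's inequality again, we obtain
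\[
2E(v,w)-2E(v_0,w_0)\geq\big(\tfrac1{25}-C\eps\big)\int\big(|\na\eta|^2+|\na\zeta|^2\big).
\]
So for small $\eps$ the map $(v_0,w_0)$ is minimising. It is singular at $0$, and by Theorem \ref{thm:main} its tangent maps there are exactly the maps $((p,0),w_0)$ with $p\in K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Take $d=1$, $K=[-\frac14,\frac14]$ and $Y=S^1$. The maps $u(t)=(v(t),\mathrm{id})$ from $S^1$ solve harmonic map flow if $\dot v=-\frac12\na F(v)$, and are bounded in every $C^k$. Let $v(0)\in U$. By \eqref{eq:F1}, \eqref{eq:F2} and \eqref{eq:F5}, $v$ stays in $U$ and $s$ decreases to $0$. While $s\in[8\ell_j,16\ell_j]$, the point $x$ moves monotonically towards $p_j$. By \eqref{eq:F4} it takes time $4\ell_j/a_j^2$ for $s$ to cross $[11\ell_j,13\ell_j]$, and in this time $|x-p_j|$ is multiplied by $\exp(-2\ell_j/a_j)$, which tends to zero. By \eqref{eq:pj}, the limit set of $v(t)$ is $K\times\{0\}$.
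\end{proof}

\section{A gradient inequality and uniqueness for quasianalytic targets}\label{sec:3}

Both parts of Theorem \ref{thm:qa} rest on the following inequality, which is due to Simon \cite{Simon83} for analytic targets. We fix a real analytic embedding $N\subset\R^\nu$, which exists by \cite{Morrey}. It is not required to be isometric, and we use it to measure differences of maps. We write $\tau(u)$ for the tension field with respect to $g_N$.

\begin{thm}\label{thm:loj}
Let $M$ be quasianalytic, let $(N,g_N)$ be a $C^M$ target, and let $\varphi\colon\Sigma\to N$ be a smooth harmonic map from a smooth closed Riemannian manifold. Then there are $\theta\in(0,\frac12]$, $\sigma>0$ and $C<\infty$ such that every $u\colon\Sigma\to N$ with $\norm{u-\varphi}_{C^3}\leq\sigma$ satisfies
\begin{equation}\label{eq:loj}
|E(u)-E(\varphi)|^{1-\theta}\leq C\norm{\tau(u)}_{L^2(\Sigma)} .
\end{equation}
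\end{thm}

Before proving this we deduce Theorem \ref{thm:qa} from it. The deduction is that of \cite{Simon83} and \cite[Chapter 3]{SimonBook}. We include it to make clear that it uses only smoothness of the target.

\begin{proof}[Proof of Theorem \ref{thm:qa}]
(1) Take $z=0$, and let $\varphi\colon S^{n-1}\to N$ be the restriction of the regular tangent map. We write $u(t)$ for the map $\omega\mapsto u(\exp(-t)\omega)$ on $S^{n-1}$, and set
\[
\mu(t)=\int_t^\infty\norm{\partial_tu}_{L^2(S^{n-1})}^2\,dt' ,
\]
with the norm taken in $g_N$. For $r=\exp(-t)$ the monotonicity formula reads
\[
\frac{r^{2-n}}2\int_{B_r}|\na u|^2=\frac{E(\varphi)}{n-2}+\mu(t).
\]
Comparing $u$ on $B_r$ with the homogeneous extension of its boundary values, we obtain
\begin{equation}\label{eq:compare}
(n-2)\mu(t)\leq E(u(t))-E(\varphi).
\end{equation}

There is $\delta>0$ with the following property: if $T$ is sufficiently large and $\norm{u(t)-\varphi}_{L^2}\leq\delta$ for $|t-T|\leq2$, then $u$ is smooth on $[T-1,T+1]\times S^{n-1}$ and is within $\sigma$ of $\varphi$ in $C^3$ there. Indeed, a sequence of counterexamples with $\delta\to0$ and $T\to\infty$ would converge strongly in $W^{1,2}$ to the smooth map $\varphi$, and hence smoothly by the $\eps$-regularity theorem \cite{SU1}.

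For such a $T$, the map $\partial_tu$ solves a linear elliptic system with uniformly controlled coefficients, obtained by differentiating the equation $\tau(u(t))=(n-2)\partial_tu-\na_t\partial_tu$. Interior estimates give $\norm{\tau(u(T))}_{L^2}^2\leq C(\mu(T-1)-\mu(T+1))$. Together with \eqref{eq:loj} and \eqref{eq:compare} this yields
\begin{equation}\label{eq:step}
\mu(T+1)^{2-2\theta}\leq C\big(\mu(T-1)-\mu(T+1)\big).
\end{equation}
If $0\leq b\leq a\leq1$ and $b^{2-2\theta}\leq C(a-b)$, then $(a-b)^{1/2}\leq C'(a^\theta-b^\theta)$. For $b\geq a/2$ this follows from $a^\theta-b^\theta\geq\theta a^{\theta-1}(a-b)$, and for $b<a/2$ from $a^{1/2}\leq a^\theta$. So \eqref{eq:step} and the Cauchy--Schwarz inequality imply
\begin{equation}\label{eq:length}
\int_{T-1}^{T+1}\norm{\partial_tu}_{L^2}\,dt\leq C\big(\mu(T-1)^\theta-\mu(T+1)^\theta\big).
\end{equation}

Since $\varphi$ arises from a tangent map, we can choose $T_0$ as large as we like with $\norm{u(T_0)-\varphi}_{L^2}$ as small as we like. Let $k\geq0$ and suppose that \eqref{eq:length} holds for $T=T_0+2i+1$ whenever $0\leq i<k$. Summing these inequalities, we find that for $T_0-1\leq t\leq T_0+2k+3$,
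\[
\norm{u(t)-\varphi}_{L^2}\leq\norm{u(T_0)-\varphi}_{L^2}+C\mu(T_0)^\theta+C\mu(T_0-1)^{1/2}\leq\delta ,
\]
for a choice of $T_0$ that is independent of $k$. Hence \eqref{eq:length} holds for $T=T_0+2k+1$ as well. By induction $\int_{T_0}^\infty\norm{\partial_tu}_{L^2}\,dt<\infty$. Thus $u(t)$ converges in $L^2$, necessarily to $\varphi$, and the tangent map is unique.

(2) The energy $E(u(t))$ decreases to $E(\varphi)$. By continuous dependence on the initial data, the flow starting at $\varphi$ has constant energy, so $\varphi$ is harmonic. We may assume that $E(u(t))>E(\varphi)$ for all $t$, since otherwise the flow is eventually constant.

For large $i$ let $[t_i,T_i)$ be the maximal interval on which $\norm{u(t)-\varphi}_{C^3}<\sigma$. On this interval \eqref{eq:loj} gives $-\frac d{dt}(E(u(t))-E(\varphi))^\theta\geq c\norm{\partial_tu}_{L^2}$, and so
\[
\sup_{[t_i,T_i)}\norm{u(t)-\varphi}_{L^2}\leq\norm{u(t_i)-\varphi}_{L^2}+C\big(E(u(t_i))-E(\varphi)\big)^\theta\to0 .
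\]
Parabolic regularity and the smooth convergence of $u(t_i)$ bound $u(t)$ in each $C^k$ on $[t_i,T_i)$, independently of $i$. By interpolation, the supremum above also tends to zero in each $C^k$ norm. Hence $T_i=\infty$ for large $i$, and $u(t)\to\varphi$ smoothly.
\end{proof}

We turn to the proof of Theorem \ref{thm:loj}. Its finite-dimensional input is the following result of Bierstone and Milman \cite[Section 6]{BM}, applied to the union of the classes defined by the shifts of $M$, as in \cite[Section 4]{BM}. It also follows from \cite{RSW} and \cite{Kurdyka}.

\begin{thm}[Bierstone--Milman]\label{thm:BM}
Let $M$ be quasianalytic, and let $\Gamma$ be a function of class $C^M$ near $0\in\R^k$. Then there are $\theta\in(0,\frac12]$ and $C<\infty$ such that $|\Gamma-\Gamma(0)|^{1-\theta}\leq C|\na\Gamma|$ near $0$.
\end{thm}

We also need to know that $C^M$ bounds pass to inverse maps between Banach spaces. Results of this kind are due to Komatsu \cite{Komatsu} in finite dimensions and to Yamanaka \cite{Yamanaka} in general; see also \cite{RS}. We give the short proof by majorants, as in \cite[Section 4]{BM}.

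\begin{lemma}\label{lem:inverse}
Let $M$ be a weight sequence and let $\Theta$ be a $C^\infty$ diffeomorphism between open subsets of Banach spaces. Suppose that, at every point, $\norm{(D\Theta)^{-1}}\leq C$ and $\norm{D^k\Theta}\leq C^kk!\,M_k$ for all $k\geq1$. Then there is a constant $C_1$ such that $\norm{D^k(\Theta^{-1})}\leq C_1^kk!\,M_k$ at every point, for all $k\geq1$.
\end{lemma}

\begin{proof}
After increasing $C$ we may replace $M_k$ by $m_k=M_k/M_1$ in the hypothesis. For $k\geq2$, log-convexity gives $m_i\leq m_k^{(i-1)/(k-1)}$ whenever $1\leq i\leq k$. Hence
\begin{equation}\label{eq:logconvex}
m_jm_{i_1}\cdots m_{i_j}\leq m_k\qquad\text{if }i_1,\dots,i_j\geq1\text{ and }i_1+\dots+i_j=k .
\end{equation}
Let $\xi_k$ be the Taylor coefficients at $t=0$ of a curve $\Theta^{-1}(z+t\zeta)$ with $\norm\zeta=1$. Then $\norm{\xi_1}\leq C$, and for $k\geq2$,
\[
D\Theta(\xi_0)\,\xi_k=-\sum_{j=2}^k\ \sum_{i_1+\dots+i_j=k}\frac1{j!}D^j\Theta(\xi_0)[\xi_{i_1},\dots,\xi_{i_j}] .
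\]
By induction and \eqref{eq:logconvex} we get $\norm{\xi_k}\leq y_km_k$, where $y(t)=\sum_{k\geq1}y_kt^k$ solves $y=Ct+C\sum_{j\geq2}C^jy^j$. This solution is analytic near $0$ by the implicit function theorem, so $y_k\leq C_2^k$. We have thus bounded $D^k(\Theta^{-1})$ on the diagonal, and polarisation costs a further factor of at most $k^k/k!\leq3^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loj}]
Let $\Pi$ be the Euclidean nearest point projection onto $N$, which is analytic near $N$. The coefficients $G_{ab}$ of $\Pi^*g_N$ are then of class $C^M$. Fix $\alpha\in(0,1)$. Every map that is close to $\varphi$ in $C^{2,\alpha}$ can be written uniquely as $u=\Pi(\varphi+\xi)$, where $\xi$ is a small $C^{2,\alpha}$ section of $\varphi^*TN\subset\Sigma\times\R^\nu$. With $q=\varphi+\xi$, its energy is
\[
\cE(\xi)=\frac12\int_\Sigma G_{ab}(q)\langle\na q^a,\na q^b\rangle .
\]
The gradient $\cM(\xi)$ of $\cE$ with respect to the Euclidean $L^2$ product is the orthogonal projection to $\varphi^*TN$ of the vector with components
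\begin{equation}\label{eq:M}
-\operatorname{div}\big(G_{ab}(q)\na q^b\big)+\tfrac12\partial_aG_{bc}(q)\langle\na q^b,\na q^c\rangle .
\end{equation}
As $D\cE(\xi)\eta=-\int g_N(\tau(u),D\Pi(q)\eta)$, we have $|\cM(\xi)|\leq C|\tau(u)|$ pointwise. It therefore suffices to prove \eqref{eq:loj} with $\cM(\xi)$ in place of $\tau(u)$.

The linearisation $\cL=D\cM(0)$ is formally self-adjoint. It is elliptic because $G$ is positive definite on $TN$. Let $P$ be the $L^2$ projection onto its kernel $\cK$, which is finite-dimensional and consists of smooth sections. Then $\cL+P$ is an isomorphism both from $C^{2,\alpha}$ to $C^{0,\alpha}$ and from $W^{2,2}$ to $L^2$. So $\Phi=\cM+P$ is a smooth diffeomorphism between neighbourhoods of $0$ in $C^{2,\alpha}$ and in $C^{0,\alpha}$. Let $\Psi$ be its inverse, and define
\[
\Gamma=\cE\circ\Psi\qquad\text{near $0$ in }\cK .
\]

We claim that $\Gamma$ is of class $C^{M'}$, where $M'_k=M_{k+2}/M_2$. Let $H$ be one of the functions $G_{ab}$ or $\partial_aG_{bc}$. The $k$th derivative of $\xi\mapsto H(\varphi+\xi)$, as a map from $C^{2,\alpha}$ to $C^{0,\alpha}$, is
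\[
(\eta_1,\dots,\eta_k)\mapsto D^kH(\varphi+\xi)[\eta_1,\dots,\eta_k].
\]
Since $C^{0,\alpha}$ is a Banach algebra, for small $\xi$ the norm of this derivative is at most
\[
C^{k+1}\big(\sup|D^kH|+\sup|D^{k+1}H|\big)\leq\tilde C^{k+1}k!\,M'_k ,
\]
where the suprema are taken over a fixed compact neighbourhood of $N$. Now $\cE$ and \eqref{eq:M} are obtained from finitely many such maps by multiplying with polynomials of degree at most two in $\na\xi$ and $\na^2\xi$, with smooth coefficients, and applying bounded linear maps. The Leibniz rule therefore gives
\[
\norm{D^k\cE}+\norm{D^k\Phi}\leq C^kk!\,M_k'\qquad\text{for all }k\geq1,
\]
on a fixed neighbourhood of $0$. We can thus apply Lemma \ref{lem:inverse} near the origin to $\Theta(\xi,\lambda)=(\Phi(\xi),\lambda-\cE(\xi))$, where $\lambda\in\R$. As $\Theta^{-1}(\zeta,0)=(\Psi(\zeta),\Gamma(\zeta))$ for $\zeta\in\cK$, the claim follows.

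The sequence $M'$ is again a weight sequence satisfying \eqref{eq:qa}. Theorem \ref{thm:BM} and the chain rule now give
\begin{equation}\label{eq:reduced}
|\cE(\Psi(\zeta))-\cE(0)|^{1-\theta}\leq C|\na\Gamma(\zeta)|\leq C\norm{\cM(\Psi(\zeta))}_{L^2}\qquad\text{for small }\zeta\in\cK .
\end{equation}

It remains to pass from $\Psi(\cK)$ to a full neighbourhood of $0$. If $\xi$ and $\eta$ are small in $C^2$, then $\cM(\xi)-\cM(\eta)-\cL(\xi-\eta)$ is given by a second order linear operator with uniformly small coefficients, applied to $\xi-\eta$. Hence
\begin{equation}\label{eq:L2}
\norm{\cM(\xi)-\cM(\eta)}_{L^2}\leq C\norm{\xi-\eta}_{W^{2,2}}\leq C\norm{\Phi(\xi)-\Phi(\eta)}_{L^2}.
\end{equation}
Given a small $\xi$, choose $\eta=\Psi(P\xi)$, so that $\Phi(\xi)-\Phi(\eta)=\cM(\xi)$. By \eqref{eq:L2} we have $\norm{\xi-\eta}_{W^{2,2}}\leq C\norm{\cM(\xi)}_{L^2}$, and $\norm{\cM}_{L^2}\leq C\norm{\cM(\xi)}_{L^2}$ on the whole segment from $\xi$ to $\eta$. Integration along this segment gives $|\cE(\xi)-\cE(\eta)|\leq C\norm{\cM(\xi)}_{L^2}^2$. Combining this with \eqref{eq:reduced} for $\zeta=P\xi$, we obtain
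\[
|\cE(\xi)-\cE(0)|\leq C\norm{\cM(\xi)}_{L^2}^2+C\norm{\cM(\xi)}_{L^2}^{1/(1-\theta)} .
\]
Since $\theta\leq\frac12$ and $\cM(\xi)$ is bounded, this proves \eqref{eq:loj}.
\end{proof}

\begin{rem}\label{rem:converse}
The construction of $\Psi$ needs only a smooth metric, and it gives a converse to Corollary \ref{cor:continuum}. The set $\mathcal T$ of tangent maps of a minimiser at a point is the limit set of a precompact curve in $L^2(B_1)$, so it is nonempty, compact and connected. Suppose that all its elements are regular. By the compactness and $\eps$-regularity theorems for minimising maps, convergence in $\mathcal T$ implies smooth convergence on $S^{n-1}$. Near a given $\varphi\in\mathcal T$ every harmonic map satisfies $\xi=\Psi(P\xi)$, so $P$ embeds a compact neighbourhood of $\varphi$ in $\mathcal T$ into $\cK$. Hence $\mathcal T$ has finite topological dimension.
\end{rem}

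\begin{thebibliography}{99}

\bibitem{BZ} F. Bethuel and X. Zheng, \emph{Density of smooth functions between two manifolds in Sobolev spaces}, J. Funct. Anal. \textbf{80} (1988), 60--75.

\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Resolution of singularities in Denjoy--Carleman classes}, Selecta Math. (N.S.) \textbf{10} (2004), 1--28.

\bibitem{CN} J. Cheeger and A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. \textbf{66} (2013), 965--990.

\bibitem{GW} R. Gulliver and B. White, \emph{The rate of convergence of a harmonic map at a singular point}, Math. Ann. \textbf{283} (1989), 539--549.

\bibitem{Hartman} P. Hartman, \emph{On homotopic harmonic maps}, Canad. J. Math. \textbf{19} (1967), 673--687.

\bibitem{Hirsch} J. Hirsch, \emph{Nonunique tangent maps at isolated singularities of minimizing $p$-harmonic maps}, arXiv:2509.02740.

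\bibitem{Hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem{JK} W. J\"ager and H. Kaul, \emph{Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. \textbf{343} (1983), 146--161.

\bibitem{Komatsu} H. Komatsu, \emph{The implicit function theorem for ultradifferentiable mappings}, Proc. Japan Acad. Ser. A \textbf{55} (1979), 69--72.

\bibitem{Kurdyka} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier \textbf{48} (1998), 769--783.

\bibitem{Luckhaus} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. \textbf{37} (1988), 349--367.

\bibitem{Morrey} C. B. Morrey, \emph{The analytic embedding of abstract real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 159--201.

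\bibitem{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. \textbf{185} (2017), 131--227.

\bibitem{RS} A. Rainer and G. Schindl, \emph{Equivalence of stability properties for ultradifferentiable function classes}, arXiv:1407.6673.

\bibitem{RSW} J.-P. Rolin, P. Speissegger and A. J. Wilkie, \emph{Quasianalytic Denjoy--Carleman classes and o-minimality}, J. Amer. Math. Soc. \textbf{16} (2003), 751--777.

\bibitem{SU1} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. \textbf{17} (1982), 307--335.

\bibitem{SU2} R. Schoen and K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. \textbf{18} (1983), 253--268.

\bibitem{Simon83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

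\bibitem{SimonBook} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Lectures in Mathematics ETH Z\"urich, Birkh\"auser, 1996.

\bibitem{Topping} P. M. Topping, \emph{Rigidity in the harmonic map heat flow}, J. Differential Geom. \textbf{45} (1997), 593--610.

\bibitem{White} B. White, \emph{Nonunique tangent maps at isolated singularities of harmonic maps}, Bull. Amer. Math. Soc. (N.S.) \textbf{26} (1992), 125--130.

\bibitem{Yamanaka} T. Yamanaka, \emph{Inverse map theorem in the ultra-$F$-differentiable class}, Proc. Japan Acad. Ser. A \textbf{65} (1989), 199--202.

\end{thebibliography}

\end{document}
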